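# A finitely presented branch group with Kazhdan's property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented branch group. It is just-infinite, has the congruence subgroup property, and has Kazhdan's property (T).

## 1. Introduction

Let G be a group of automorphisms of a rooted tree. The *rigid stabiliser* Rist(m) is generated by the elements of G supported below a single vertex of level m. A level-transitive G is a *branch group* if every Rist(m) has finite index. Just-infinite branch groups form one of the three basic classes of just-infinite groups [Gr]. Two long-standing questions ask whether a branch group can be finitely presented, and whether it can have property (T); see the problem lists in [BGS, Kou]. We answer both.

**Theorem.** There is a group G of automorphisms of the regular rooted tree of degree 2¹⁰⁰ such that:

1. G is a branch group, and every nontrivial normal subgroup contains a level stabiliser;
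2. G is finitely presented;
3. G has property (T).

**Previous results.** Bartholdi [Ba] proved that finitely generated contracting regular branch groups have finite *endomorphic* presentations, but are never finitely presented. Benli [Ben] proved that the profinite completion of Grigorchuk's group is not finitely presented either. Towards (T), Delzant and Grigorchuk [DG] characterised the finitely generated branch groups with property FA. Matte Bon, Nekrashevych and Zheng [MNZ] recently found one with property FW; it is amenable, so it does not have (T). To my knowledge, no branch group satisfying (2) or (3) was known.

**Method and credit.** Bartholdi, Siegenthaler and Zalesskii [BSZ] control congruence kernels through rigid stabilisers and their abelianisations, which here gives the second half of (1). They also describe the branch completion of the Hanoi group by finitely many equations, and all their translates, in a Boolean ring of functions. Our group G is built over a similar ring, and we turn its finite set of equations into a finite group presentation.

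The multilinear transvections and the strategy for (T) come from [CK, BK]. The use of spare indices follows [KM, BC]. Section 4 is inspired by block decompositions of reversible cellular automata [Kar], and binary counters are a standard device in aperiodic tilings.

**Results used.** Put n=100, V=F₂ⁿ, A=V⋊GL(V) and [a,b]=aba⁻¹b⁻¹. For a unital Boolean ring S put A(S)=Sⁿ⋊GLₙ(S). With the convention x₀=1, let e_{ij}(s) be the affine map x_i↦x_i+sx_j, where 1≤i≤n, 0≤j≤n and i≠j.

- **(K1)** A nontrivial normal subgroup of a branch group contains Rist(m)′ for some m [BSZ, Corollary 2.3; Gr].
- **(K2)** For any n≥5, A(S) is presented by the Steinberg relations: e_{ij}(s) is additive in s; [e_{ij}(s),e_{km}(s′)]=1 if j≠k and i≠m; and [e_{ij}(s),e_{jm}(s′)]=e_{im}(ss′) if i≠m. For GLₙ(F₂) this is Steinberg's theorem [Mi, §9]. It passes to finite products and direct limits of rings, and the relations involving the index 0 present the semidirect product.
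- **(K3)** H₁(A,ℤ)=H₂(A,ℤ)=0. This follows from the Lyndon–Hochschild–Serre spectral sequence. Indeed, GL(V) has trivial H₁ and H₂ [Mi], H₁(GL(V),V)=0 [Bel], and V and Λ²V have zero coinvariants.
- **(K4)** Let a group be generated by four finite subgroups H_a. Suppose that for a≠b, in every nontrivial irreducible unitary representation of ⟨H_a,H_b⟩, unit vectors fixed by H_a and H_b respectively have inner product of modulus at most ε<1/3. Then the group has (T) [EJ; Kas, Theorem 1.2].

## 2. The group

### Sites and moves

The set of *sites* is L=ℕ³, where 0∈ℕ. The *height* of l is h(l)=l₁+l₂+l₃. A *move* is one of the following finitely many partial maps of L:

- a *step* l↦l+ν, where ν∈ℤ³, all ν_i≤1 and Σν_i=−1, defined when l+ν∈L;
- the *reset* π_i, which sets l_i to 0, defined when l_i>0.

Every move lowers the height and raises each coordinate by at most 1. Words in the moves act on the right. We name three kinds of step:

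- d_i subtracts 1 from coordinate i;
- s_{ij} subtracts 2 from coordinate i and adds 1 to coordinate j;
- r_i subtracts 3 from coordinate i and adds 1 to the other two.

For i≠j there are two *colours* L→F₂: the truth value of l_i<l_j, and the binary digit of l_i in position l_j. The *definable* sets form the Boolean algebra generated by the sets {l: l·u is defined} and {l: l·u is defined and c(l·u)=1}, for words u and colours c.

**Lemma 1.**

(a) The sets {l_i≥a}, {l_i≡a mod 2^m} and {l: l·u=l·v} are definable.

(b) For every site z, some cofinite set has a finite definable partition such that, on each piece, one nonempty word sends every site to z.

*Proof.* (a) The first set is the domain of d_i^a. Suppose l_i≥2m and t<m. Reset a coordinate j≠i if it is nonzero, and apply s_{ij}^t d_i^{2m−2t}. A colour of the resulting site is digit t of l_i−2m. This handles the second set. For the third, each coordinate of l·u is either a constant or the corresponding l_i plus a constant.

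(b) Outside a finite set, some l_i is large. Reset the other nonzero coordinates. Let {i,j,k}={1,2,3} and apply s_{ij}^m π_i, with m=z_j+2z_i+2z_k. Then reach z using s_{ji} and s_{jk}. ∎

### Gates

Enumerate L in order of nondecreasing height. This identifies V^L with the boundary of the 2ⁿ-regular rooted tree. The n coordinates of V are called *registers*.

We work with functions L×V^L→F₂. Let x_k be the function whose value at (l,x) is register k of x(l). Put (u\*f)(l,x)=f(l·u,x), with value 0 if l·u is undefined.

For a set J of registers, let S_J be the Boolean ring generated by the indicators of definable sets and the functions u\*x_k, with k∈J and u **nonempty**. Write S_k if J={k}, and S if J contains all registers.

A *local map* is a transformation x(l)↦a(l,x)x(l) with a∈A(S). Local maps are tree automorphisms and are closed under composition. In a local map f, the site l *reads* l′≠l if (fx)(l) depends on x(l′). In that case l′=l·u, with |u| bounded in terms of f. For definable I, let f|I be the local map that agrees with f at the sites of I and changes no other site.

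For definable E, a *gate on E* is a local map that changes only sites of E, and in which no site of E reads a site of E.

Let S_J^E consist of the elements of S_J that vanish off E and are independent of x|_E. This ring has unit 1_E. It is generated by the definable subsets of E and the functions

b_{u,k}=1_E·u\*(1_{L∖E}x_k), for k∈J and u nonempty.

The gates on E form the group A(S^E).

**Definition.** G is the group generated by all gates.

The following relations hold in G.

- **(R1)** The multiplication table of each A(S^E).
- **(R2)** Let E∩F=∅, let f be a gate on E, and let g be a gate on F that reads no site of E. Then gfg⁻¹ equals a gate f′ on E.

## 3. Proof of Theorem (1)

Singletons are definable, so G is level-transitive.

Let N_t be generated by the gates on subsets of {h>t}. It is perfect. Every gate splits into its restrictions to {h≤t} and {h>t}. By (R2), N_t is normal and G is the product of N_t and the subgroup generated by the gates on subsets of {h≤t}. That subgroup acts faithfully on V^{\{h≤t\}}. Hence N_t is the stabiliser of this level of the tree.

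Fix t. By Lemma 1(b), for large T the functions

χ_v = [h(l)>T and x agrees with v on {h≤t}]

belong to S, for all v∈V^{\{h≤t\}}. If E⊂{h>T}, the 1_Eχ_v are orthogonal idempotents of S^E with sum 1_E. Thus each gate on E is a product of gates, each supported below one vertex v. The rigid stabiliser of this level therefore contains N_T, and G is branch.

By (K1), every nontrivial normal subgroup contains some N_T′=N_T. ∎

## 4. The gate relations present G

Let Γ be the abstract group generated by the gates subject to (R1) and (R2). A *circuit on W* is a word w=g_N⋯g₁ of gates on subsets of the definable set W, with g₁ applied first.

The circuit is *acyclic* if there is an integer function on W, with finitely many values and definable level sets, that strictly decreases whenever a site of W reads a site of W in one of its gates.

**Lemma 2.** Let w be acyclic, with level sets W₁,…,W_k in increasing order, and let f be the transformation it defines. Then w=(f|W₁)⋯(f|W_k) in Γ.

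*Proof.* Let H_j be the group of gates on W_j that read no W_i with i≥j. By (R1), each gate of w is a product of elements of these groups. By (R2), H_i normalises H_j in Γ when i<j. So w=f₁⋯f_k with f_j∈H_j.

When f_j is applied, neither W_j nor any site it reads has been changed. Hence f_j=f|W_j. ∎

**Lemma 3.** Let w=g_N⋯g₁ be a circuit on W. Let I₀⊃⋯⊃I_N be definable sets such that every site of W read in g_t by a site of I_t lies in I_{t−1}. Put p=(g_N|I_N)⋯(g₁|I₁).

(a) In Γ we have w=qp, where q is a circuit of N gates on W∖I_N.

(b) If p is acyclic and the transformation w changes no site of I_N, then w equals in Γ a circuit on W∖I_N.

In both new circuits, every read is a chain of at most N reads from the gates of w.

*Proof.* Write g_t=q_tp_t, where p_t=g_t|I_t and q_t is a gate on a subset of W∖I_t. For s>t, the gate p_s neither changes nor reads a site of W∖I_t. So (R2) moves all the p_s to the right, replacing q_t by its conjugate under p_N⋯p_{t+1}. This proves (a), including the assertion about reads.

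As transformations, p and w agree on I_N. Applying Lemma 2 to p gives (b). ∎

**Proposition 4.** The map Γ→G is an isomorphism.

*Proof.* Let m_r(l) be the r-th largest coordinate of l, and put m₄=0. We prove the following for r=3,2,1:

> A circuit w on {m_{r+1}≤B} that is trivial in G equals in Γ a circuit on {m_r≤B′}, for some B′.

This suffices. A circuit on the finite set {m₁≤B′} is acyclic by height, so Lemma 2 applies to it.

Write m=m_r. Suppose w has N≥1 gates, all reading along words of length at most ρ≥1. Put B₁=B+Nρ and B₂=B₁+Nρ.

*Separating the far region.* Apply Lemma 3(a) with I_t={m≤B₂−tρ}. We get w=qp, with p on {m≤B₂} and q on

W={m_{r+1}≤B, m>B₁}.

Since qp is trivial in G, the transformation q changes no site with m>B₂.

Suppose l∈W reads l′∈W in a gate of q. Then l′=l·u with |u|≤Nρ. Coordinates of l that are at most B end at most B₁, and so does any coordinate that is reset. Since l′ has r coordinates above B₁, none of the r large coordinates of l is reset. With M=9B₁, such a read therefore lowers h by between 1 and M, and lowers m by at most M.

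*Cutting at periodic heights.* Put M′=NM. Choose a power of two H>2M′, and let θ∈[0,H) be h mod H. Its level sets are definable by Lemma 1. Apply Lemma 3(b) to q with

I_t={m>B₂+tM, tM≤θ≤2M′}.

The restricted circuit is acyclic because θ decreases. We obtain a circuit q′, of some length N′, on W′=W∖I_N. Its reads within W′ lower h and m by at most M′.

*Erasing the far region.* Apply Lemma 3(b) to q′ with I′_t={m>B₂+(t+1)M′}. On W′∩I′₀ the residue θ avoids [M′,2M′], and no read can jump over this interval. So the residue of h−2M′−1 in [0,H) decreases along reads within this set. The restricted circuit is again acyclic.

Thus q equals a circuit on {m≤B₂+(N′+1)M′}, and so does w=qp. ∎

## 5. Finitely many rules describe the sites

In this section i,j,k denote distinct coordinates. Let ξ_l(u) be the list of colours of l·u, or ⊥ if l·u is undefined.

Consider any function ξ from words to lists of colour values or ⊥. Call u *defined* if ξ(u)≠⊥. A *model* for u is a site l with ξ(uv)=ξ_l(v) for all |v|≤10.

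Let ∼ be the equivalence relation generated by upv∼up′v whenever u is defined, p and p′ have length 1 or 2, and l·p and l·p′ are defined and equal for every model l for u.

Call ξ a *formal pattern* if:

- the empty word is defined, and prefixes of defined words are defined;
- every defined word has a model;
- ξ is constant on ∼-classes.

**Proposition 5.** For every formal pattern ξ and every N, there is a site l such that, for all words u,v of length at most N, we have ξ(u)=ξ_l(u), and u∼v whenever l·u and l·v are defined and equal.

*Proof.* **Step 1: coordinates.** For defined u, put a_i(u)=sup{m: ud_i^m is defined}. These numbers change under a move φ as coordinates do, with ∞ unchanged by steps.

If a_i(u)≤4 or φ=π_i, this is seen in a model. Otherwise uφd_i∼ud_iφ, so a_i(uφ)=1+a_i(ud_iφ). Iterating proves the claim, for finite and infinite a_i(u) alike.

If a_i(∅) is finite, put X_i=ℕ and o_i=a_i(∅). Otherwise put X_i=ℕ⊔(ω_i+ℤ) and o_i=ω_i, and call the elements of ω_i+ℤ *infinite*. The defined words are exactly the paths of moves from o in X=X₁×X₂×X₃.

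Two subpaths of length 1 or 2 with the same endpoints may be exchanged under ∼. Indeed, a model agrees with the starting point in the coordinates below 10, and has its other coordinates at least 10.

**Step 2: paths with the same endpoints are equivalent.**

*(a) Paths consisting of steps.* A step adds (1,1,1) and removes four units. For paths from y to z, the number of steps and the number of units removed from each coordinate are fixed.

Label the units removed from coordinate i by (i,1),(i,2),…. Give (i,s) the *release time* s−y_i, or −∞ if y_i is infinite. The paths are exactly those given by schedules that remove four units at each time 1,2,…, with no unit removed before its release time.

Fix a total order of the units refining release time. If two units at consecutive times are out of order, exchange them. The schedule remains valid and only two consecutive steps change. This process ends at the unique sorted schedule.

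*(b) Resets of finite coordinates.* These are removed using π_i∼d_iπ_i when the coordinate is at least 2, and π_i∼d_i when it is 1.

*(c) Resets of infinite coordinates.* Let y_i be infinite and let s be a path of steps from y. For every large m, part (a) gives sd_i^b∼r_i^m s′, for some b≥0 and some sequence s′ of decrements of the other two coordinates. Hence

sπ_i ∼ sd_i^bπ_i ∼ r_i^m s′π_i ∼ r_i^mπ_i s′.

By induction on the number of resets, two paths with the same endpoints and the same order of infinite resets are equivalent.

*(d) Changing the order.* The endpoints determine which infinite coordinates are reset. If these are i and j, there is a path with the given endpoints of the form r_i^mπ_iπ_j s, where s uses s_{ki}, s_{kj} and d_k. Now use π_iπ_j∼π_jπ_i and (c).

If all three are reset, this argument exchanges the last two. A path of the form π_iπ_j r_k^mπ_k s exchanges the first two.

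**Step 3: classification of the colours.** By Step 2, ξ colours the set Ω of points reachable from o. Every rule valid in L that concerns sites within ten moves of one site holds in Ω.

If y∈X and y_i is infinite, then lowering y_i far enough gives a point of Ω. To reach it, reset the other coordinates where necessary, apply a high power of r_i, and decrement. We say *deep* for all sufficiently low infinite values.

The colours for (i,j) are invariant under π_k. So they are functions on the projection of Ω to X_i×X_j. Call the pairs in this projection *visible*.

*The order colours.* These are invariant under decrementing both arguments. So they are the obvious ones if either argument is finite. For infinite arguments, monotonicity gives δ_{ij}∈ℤ∪{±∞} with

ω_i+a<ω_j+b ⇔ a−b<δ_{ij}.

Any triple can be translated into Ω by lowering its infinite entries equally. The order rules therefore give δ_{ji}=−δ_{ij}, and δ_{ik}=δ_{ij}+δ_{jk} whenever the sum makes sense. Thus the ω_i fall into linearly ordered *clusters*. Within a cluster we identify ω_j with ω_i+δ_{ij}.

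*The digit colours.* Write B(x,y) for the digit colour. For x≠0 put C(x,y)=B(x,y)+B(x−1,y); in L, this is 1 exactly when 2^y divides x. The following rules hold on visible pairs and on triples in Ω:

- **(D1)** B(x,y)=0 if x≤y.
- **(D2)** C(x,0)=1 and C(x,y+1)=C(x,y)B(x−1,y).
- **(D3)** If C(x,y)=1 and z<y, then C(x,z)=B(x−1,z)=1.
- **(D4)** If x=y, then B(x,z)=B(y,z) and B(z,x)=B(z,y).

Rule (D2) is binary incrementation. For finite x, (D1) and (D2) force the true digits at finite positions, and 0 at infinite positions. For x=ω_i+a and finite y, (D2) shows that B(x,y) is digit y of α_i+a, for some 2-adic integer α_i. By (D4), α_i does not depend on which of the other two coordinates holds y.

Now let x=ω_i+a and y∈X_j both be infinite. If C(x,y)=1, then C(x,y′)=1 for deep y′. By (D3), C(x,z)=1 for all finite z, so α_i+a=0. Thus, as x varies, B(x,y) can change only at a=−α_i.

Let β_{ij}(y) be its value for deep x. Put ε_{ij}=1 if C equals 1 at some visible pair of infinite elements of X_i×X_j, and ε_{ij}=0 otherwise. If ε_{ij}=1, then α_i∈ℤ and β_{ij}=1 at deep arguments. By (D2):

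**(∗)** If ε_{ij}=1 and a≥−α_i, then B(x,y)=β_{ij}(y)+∏β_{ij}(y′), the product being over the infinite y′<y in X_j. Otherwise B(x,y)=β_{ij}(y).

These data satisfy three constraints.

1. Unless the cluster of j is below that of i, we have β_{ij}=0 by (D1), and hence ε_{ij}=0.
2. The data respect the identifications within clusters. This is (D4), applied with deep first arguments for α and β, and deep second arguments for ε.
3. If ε_{ij}=1 and the cluster of k is below that of j, then ε_{ik}=1 and β_{ik}=1 identically. This is (D3) with y deep.

**Step 4: realisation.** Keep the finite coordinates of o. Choose M large compared with N, these coordinates, the finite δ_{ij}, and those α_i that are integers. Require also that β_{ij}=1 below ω_j−M whenever ε_{ij}=1.

Choose a representative of each cluster. We assign integers l_i to the representatives in increasing order, and use the δ_{ij} for the other members. For a lower representative j, its *window* is [l_j−M,l_j+M]. In position l_j+b of this window we prescribe the digit β_{ij}(ω_j+b).

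*Suppose all ε_{ij} vanish.* Give l_i the digits of α_i in positions 0,…,M, the digit 1 in position M+2, the prescribed digits in the windows, and 0 elsewhere. Adding the small offsets that occur changes no digit above M+2.

*Suppose some ε_{ij}=1.* Take the highest such window. Let q have the prescribed digits in the windows, 1 in every position below that window, and 0 elsewhere. This is consistent by constraint 3. Put l_i=q+1+α_i. For the small offsets a that occur, the digits of l_i+a above position M are those of q if a<−α_i, and those of q+1 otherwise. This is exactly (∗). The low digits are those of α_i+a.

In either case, finish by adding a very large power of 2 to l_i. This places its cluster and window far above the earlier ones. It also makes the digits required to vanish by constraint 1 equal to zero.

The resulting site has the required colours. For |u|,|v|≤N, the equality l·u=l·v implies o·u=o·v, and hence u∼v by Step 2. ∎

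## 6. Transvections in a finitely presented group

From now on i,j,k,m denote registers. Put M_J=S_J+Σ_{j∈J}S_Jx_j. For f∈M_J and i∉J, let τ_i(f) be the involution x_i↦x_i+f. The *basic elements* are

τ_i(1), τ_i(x_j), τ_i(cx_j), τ_i((φ\*x_j)x_k),

where i,j,k are distinct, c is a colour and φ is a move. We call i the *target*, and the other registers that occur the *arguments*.

The first three kinds are gates on L. The last is a gate on the domain of φ if φ is a reset. If φ is a step, it is a product of two gates, on the even and the odd heights. So all basic elements lie in G.

Let P be generated by corresponding *basic symbols* t_i(·), subject to all relations of length at most 10 that hold in G. We shall add finitely many further relations that hold in G.

**Proposition 6.** After doing so, there are lifts t_i(f)∈P of τ_i(f), for |J|≤6, i∉J and f∈M_J, which extend the basic symbols and satisfy:

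- **(T1)** t_i(f+f′)=t_i(f)t_i(f′);
- **(T2)** t_k(g)t_i(f)t_k(g)=t_i(f∘τ_k(g)), for k∈J and g∈M_{J∖{k}}.

Every computation in the proof involves fewer than 30 registers, so fresh registers are always available.

### Packets

Let C(i,J)≤P be generated by the basic symbols whose target is outside J and which do not have i as an argument. A *J-packet of width w* is a family (g_i)_{i∉J} in P such that:

- **(P1)** g_i centralises C(i,J).
- **(P2)** For every set W of w *auxiliary* registers outside J∪{i}, the element g_i is a product of basic symbols with targets in W∪{i} and arguments in J∪W∪{i}.
- **(P3)** t_k(x_i)g_it_k(x_i)=g_ig_k for distinct i,k∉J.

A basic symbol with arguments in J and varying target gives a packet. Packets remain packets when J or w is enlarged.

We have g_k∈C(i,J) for all i,k∉J. For k≠i, use (P2) with W avoiding i. For k=i, use g_i=g_m⁻¹t_i(x_m)g_mt_i(x_m).

Hence all entries of J-packets commute with each other. Applying (P3) twice gives g_k²=1. So the J-packets of a given width form an F₂-vector space.

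**Lemma 7.** Let g be a J-packet. For each k∉J let b^k be a (J∪{k})-packet, and suppose

t_k(x_m)b_i^k t_k(x_m)=b_i^k b_i^m for distinct i,k,m∉J.

If all these packets have width w, then d_i=[b_i^k,g_k] is independent of k and defines a J-packet of width w+1. It is additive in b and in g.

*Proof.* For k≠m, the subgroups ⟨b_i^k,g_k⟩ and ⟨b_i^m,g_m⟩ commute. Conjugating [b_i^k,g_m]=1 by t_k(x_m) therefore gives

[b_i^k,g_k][b_i^m,g_m]=1.

Using a third index, we see that d_i is independent of k.

A generator of C(i,J) commutes with b_i^k and g_k if k is chosen outside its registers. This proves (P1). For (P2), choose k∈W and use W∖{k} as the auxiliary set for both entries.

The entries of b^k, and g_k, lie in C(i,J), so they commute with d_i. The same holds for any other choice of b and g. Expanding commutators now gives additivity.

Finally, for j∉J∪{i,k}, conjugation by t_j(x_i) fixes g_k and sends b_i^k to b_i^k b_j^k. The same expansion gives (P3). ∎

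For J-packets f,g of width 2, define

(cg)_i=[t_i(cx_k),g_k],

μ_φ(f,g)_i=[[t_i((φ\*x_k)x_m),f_k],g_m].

Lemma 7 applies to the first formula. For the second, apply it over J∪{m} to the inner commutator. By additivity, the resulting family, indexed by m, satisfies the hypothesis of the lemma, so we may apply it again. Thus these operations are linear and bilinear respectively, and independent of k and m.

Both results again have **width 2**. Given W={k,m}, use these indices in the formulas. Write the entry with index k using the auxiliary set {i,m}, and the entry with index m using {i,k}.

Let T_J be the free F₂-algebra on the symbols 1 and x_j (j∈J), with linear operations c and bilinear operations μ_φ. We have constructed a homomorphism f↦(t_i(f)) from T_J to the J-packets of width 2. It is compatible with enlarging J.

Evaluate terms as functions by μ_φ(f,g)=(φ\*f)g. Evaluation maps T_J onto M_J, and t_i(f) lifts τ_i(f). Add the finitely many relations identifying t_i(cx_j) and t_i(μ_φ(x_j,x_k)) with the corresponding basic symbols.

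For terms, (T1) holds by construction. Relation (T2) holds with f∘τ_k(g) interpreted as the substitution x_k↦x_k+g. For f=x_k this follows from (P3), and for the other generators from (P1). The general case follows by induction on f: the basic symbols in the two defining formulas have fresh indices, so they commute with t_k(g).

It remains to arrange that t_i(f) depends only on the function represented by f.

### Finitely many identities

Write μ_φ(f) for the operator μ_φ(f,·). For an operator σ, put φ\*σ=μ_φ(σ1), and define u\*σ by iteration. For a term f, put (uφ)\*f=u\*(μ_φ(f)).

For each J with |J|≤6, consider the following operator identities. The letters f and g stand for arbitrary terms.

- **(I1)** The operators c and μ_φ(f) all commute.
- **(I2)** μ_φ(σg)=(φ\*σ)μ_φ(g), for σ=id, c or μ_ψ(f).
- **(I3)** μ_φ(x_k)²=μ_φ(x_k), for k∈J.
- **(I4)** A finite generating set of the polynomial relations among the functions u\*1 and u\*c with |u|≤10.
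- **(I5)** e·(p\*f)=e·(p′\*f). Here e is the indicator polynomial of a list of values of the functions in (I4), and p,p′ are words of length 1 or 2 that are defined and agree at every site with those values.

All of them hold under evaluation. Applied to a further term, they are finitely many identities, each multilinear in at most three placeholders.

Impose each on the packets in P, with fresh variables in the placeholders. This adds finitely many relations. By (T2), a fresh variable y can be replaced by y+f. By multilinearity and (T1), it can then be replaced by f. So all instances hold in P.

Let T̄ be the quotient of T_J by all these instances. We show that **evaluation is injective on T̄**.

Let Σ be the unital algebra of operators on T̄ generated by the c and the μ_φ(f). It is commutative by (I1). By induction on products, (I2) holds for all σ∈Σ, and φ\* is an additive and multiplicative map of Σ.

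Induction on terms now shows that T̄=Σ·1+Σ_{j∈J}Σ·x_j, and that Σ is generated by the u\*1, the u\*c, and the u\*x_k with u nonempty. These are idempotent by (I3) and (I4), so Σ is Boolean.

Suppose σ∈Σ is nonzero. Choose a unital homomorphism η:Σ→F₂ with η(σ)=1. Call u defined if η(u\*1)=1, and in that case give it the colours η(u\*c).

If u is undefined, then η∘u\*=0. Also η(u\*x_k)=0 in this case, by (I2) for the identity operator. If u is defined, then η∘u\* is unital, so u has a model by (I4).

Apply u\* to (I5), taking for f the terms (v\*1)1, (v\*c)1, (v\*x_k)1 and x_k. This shows that definedness, colours and the values η(u\*x_k) are constant on ∼-classes. In particular we have a formal pattern.

Apply Proposition 5 with N exceeding the lengths of all words in an expression for σ. It gives a site l with the correct colours. We may consistently choose x with x_k(l·u)=η(u\*x_k) for the words in question. Then σ evaluates to 1 at (l,x).

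Finally, suppose σ₀1+Σ_jσ_jx_j evaluates to zero. At a site l, the coefficients are independent of x(l), so each evaluates to zero. Hence each is zero in Σ. This proves injectivity, and Proposition 6. ∎

## 7. Proof of Theorem (2)

We lift all gates to P so that (R1) and (R2) hold.

For s in a Boolean ring, let A_s be the copy of A acting where s=1 and trivially elsewhere. Since A is perfect, [A_s,A_{s′}]=A_{ss′}. So if a Boolean ring R is generated by unital subrings R_α, then A(R) is generated by the A(R_α).

**Lemma 8.** Let F be the free Boolean ring on a set Z, and let F_T be the subring generated by T⊂Z. Then A(F) is the colimit of the groups A(F_T), |T|≤3, along their inclusions.

*Proof.* We may assume Z finite and induct on |Z|≥4. The colimit H is perfect, maps onto A(F), and is generated by the A(F_T) with |T|≤1.

Fix z∈Z. Let H⁺ and H⁻ be generated by the factors A(zF_T) and A((1+z)F_T) respectively, over all T with z∈T and |T|≤2. They generate H. They commute, because any two such T lie in a common triple. So both are normal, and H⁺∩H⁻ is central.

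The quotient H/H⁺ is generated by the A(F_T) with z∉T. By induction, it is a quotient of A(F_{Z∖{z}}). Setting z=0 gives an inverse to this quotient map. So the kernel of H→A(F) lies in H⁺, and similarly in H⁻.

Thus H is a perfect central extension of a finite direct power of A. By (K3), the kernel is trivial. ∎

**Step 1: gates that read at most three registers.** Fix a definable set E. By (T1) and (T2), the t_i(1_Ex_j) satisfy the Steinberg relations. By (K2), we obtain in particular a homomorphism γ↦γ_E from the permutations of the registers to P. Put γ(0)=0.

Let |J|≤3. The t_i(sx_j), with s∈S_J^E and i,j∉J, also satisfy the Steinberg relations. So, if γ fixes J pointwise, γ_E conjugates t_i(sx_j) to t_{γi}(sx_{γj}).

Since s is independent of x|_E, (T2) shows that t_i(sx_j) commutes with t_k(1_Ex_m) whenever k,m∉{i,j}. This holds even when k or m lies in J. Hence t_i(sx_j) commutes with γ_E whenever γ fixes i and j.

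The assignment

e_{γi,γj}(s) ↦ γ_E t_i(sx_j)γ_E⁻¹, for i,j∉J,

is therefore well defined on all elementary generators. Every Steinberg relation can be conjugated to one with indices outside J. We obtain homomorphisms A(S_J^E)→P, compatible with inclusions of J.

**Step 2: all gates on E.** Apply Lemma 8 with Z=⋃_k S_k^E. Step 1 gives a homomorphism A(F)→P. The elements s∈F for which A_s is killed form an ideal 𝔞. It contains every relation in S^E among at most three elements of Z. In particular, each S_k^E maps homomorphically to F/𝔞.

We claim that 𝔞 contains the kernel of F→S^E. Modulo the relations of the rings S_k^E, any element of F is a sum of orthogonal products 1_D∏_k s_k. Here each s_k prescribes the values of finitely many b_{u,k}. By Lemma 1, we can choose the definable sets D so that it is constant on D which of the relevant sites l·u are defined, which lie in E, and which coincide.

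If the sum is the zero function, so is each product. Different registers vary independently, so in each product some 1_Ds_k is already zero in S_k^E. This proves the claim.

We obtain homomorphisms λ_E:A(S^E)→P that lift the gates and extend the maps of Step 1.

**Step 3: independence of E.** Let D⊂E be definable. The gates on E that change only sites of D form A(1_DS^E). This group is generated by:

- all the e_{ij}(1_D);
- for each k and each s∈1_DS_k^E, one element e_{ij}(s) with j≠0, whose indices we may choose freely.

Choose i,j≠k. Then λ_E and λ_D send each generator e_{ij}(s) to t_i(sx_j), so they agree on this group. Taking D=E∩E′ shows that λ_E and λ_{E′} agree on common gates. Thus each gate has one lift, and (R1) holds.

**Step 4: conjugation.** Let E and F be disjoint definable sets. It suffices to check (R2) on generators of the two groups concerned.

The gates on F that do not read E form A(1_FS^{E∪F}). So take g=τ_p(s′x_q), where s′∈1_FS_m^{E∪F} and p,q≠m.

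The group A(S^E) is generated by elements f of two kinds:

(i) τ_i(sx_j), with s∈S_k^E and i,j∉{k,p,q,m};

(ii) τ_i(1_Ex_j), with i∉{p,q,m} or j≠p.

The omitted elements τ_i(1_Ex_p) are commutators of elements of kind (ii), through a fresh index.

For (i), (T2) says that the lift of g conjugates t_i(sx_j) to t_i((s∘g)x_j). Since s∘g∈S^E involves only the registers k,q,m, Step 1 identifies this with λ_E(gfg⁻¹).

For (ii), f and g commute in G. Their lifts commute by (T2) if i∉{p,q,m}. If j≠p, they commute by (T1) when i=p, and by (T2) with the roles reversed otherwise.

By Proposition 4, the lifts define a homomorphism λ:G→P that is a section of P→G. By (T1), every basic symbol is a product of at most two lifted gates. So λ is surjective, and G≅P is finitely presented. ∎

## 8. Proof of Theorem (3)

Divide the registers into four blocks K₀,…,K₃ of size 25. Write x^{(a)} for block a, with a taken mod 4.

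For a=1,2,3, let H_a consist of the maps

x^{(a)}↦x^{(a)}+Mx^{(a+1)}, M∈Mat₂₅(F₂),

applied at every site. Let H₀ be generated by the basic elements with target in K₀, first argument (if any) in K₁, and second argument (if any) in K₂.

These four groups are finite and abelian. Their linear elements generate GL(V), acting at all sites. Every basic element is conjugate into H₀ by a permutation of the registers. So the four groups generate G, by Section 7.

The groups H₁ and H₃ commute. Write any other pair as (X,Y), with Y one of H₁, H₂, H₃, identified with Mat₂₅(F₂). Exactly one of the two groups uses the block changed by the other.

The commutator of f∈X and M∈Y is obtained by composing with M: either in the output of f, or in the part of f that is linear in the block changed by Y. These commutators commute with both X and Y. So ⟨X,Y⟩ is finite and nilpotent of class at most 2.

Take a nontrivial irreducible unitary representation of ⟨X,Y⟩. If its image is abelian, one of the two fixed spaces is zero; this also covers the pair H₁, H₃. Otherwise, let χ be its central character and put

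Y₀={M∈Y: χ([f,M])=1 for all f∈X}.

This is a proper subgroup of Y. It is a one-sided ideal of Mat₂₅(F₂), because X is closed under composition with matrices in the relevant position. Hence [Y:Y₀]≥2²⁵.

Let v be an X-fixed unit vector. For M∉Y₀, the vector Mv is an eigenvector of X with nontrivial character, so it is orthogonal to v. The projection of v to the Y-fixed space therefore has squared norm

|Y|⁻¹ Σ_{M∈Y}⟨Mv,v⟩ ≤ 2⁻²⁵.

Thus (K4) applies with ε=2⁻¹², and G has property (T). ∎

## References

[Ba] L. Bartholdi, *Endomorphic presentations of branch groups*, J. Algebra 268 (2003).

[BGS] L. Bartholdi, R. Grigorchuk, Z. Šunić, *Branch groups*, Handbook of Algebra 3 (2003), 989–1112.

[BK] L. Bartholdi, M. Kassabov, *Property (T) and many quotients*, arXiv:2308.14529.

[BSZ] L. Bartholdi, O. Siegenthaler, P. Zalesskii, *The congruence subgroup problem for branch groups*, Israel J. Math. 187 (2012).

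[Bel] G. Bell, *On the cohomology of the finite special linear groups I, II*, J. Algebra 54 (1978).

[Ben] M. G. Benli, *Profinite completion of Grigorchuk's group is not finitely presented*, arXiv:1011.3880.

[BC] M. Ben-Or, R. Cleve, *Computing algebraic formulas using a constant number of registers*, SIAM J. Comput. 21 (1992).

[CK] P.-E. Caprace, M. Kassabov, *Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients*, arXiv:2210.00730.

[DG] T. Delzant, R. Grigorchuk, *Homomorphic images of branch groups, and Serre's property (FA)*, Progr. Math. 265 (2008).

[EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[Gr] R. Grigorchuk, *Just infinite branch groups*, New Horizons in pro-p Groups (2000), 121–179.

[Kar] J. Kari, *Representation of reversible cellular automata with block permutations*, Math. Systems Theory 29 (1996).

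[Kas] M. Kassabov, *Subspace arrangements and property T*, Groups Geom. Dyn. 5 (2011).

[Kou] E. Khukhro, V. Mazurov (eds.), *The Kourovka Notebook*, problems of the 15th issue, arXiv:1401.0300.

[KM] S. Krstić, J. McCool, *Presenting GLₙ(k⟨T⟩)*, J. Pure Appl. Algebra 141 (1999).

[MNZ] N. Matte Bon, V. Nekrashevych, T. Zheng, *Commensurating actions and self-similar groups*, arXiv:2607.13776.

[Mi] J. Milnor, *Introduction to Algebraic K-Theory*, Princeton University Press, 1971.
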